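\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=red,citecolor=red]{hyperref}
\advance\hoffset-20mm \advance\textwidth40mm

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\FF}{\mathbf F_2}
\newcommand{\tM}{\widetilde M}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fs}{\mathfrak s}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\Fr}{Fr}
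\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Mod}{Mod}

\begin{document}

\title{Tits' type alternative for transitive groups of diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a group of $C^\infty$ diffeomorphisms of a connected manifold $M$ whose closure is transitive. We show that either $G$ contains a non-abelian free subgroup, or an open subgroup of the lifted closure preserves a submersion of the universal cover onto the line, or onto the plane with its similarity structure. We deduce that in dimension at least two every doubly transitive group of diffeomorphisms contains a non-abelian free subgroup, except for the similarity groups of the plane. So does every transitive group, unless $\pi_1(M)$ is solvable and $M$ is covered by a Euclidean space. This settles the smooth case of a question stated by Arzhantsev and Zaidenberg. We also settle it for homeomorphisms of surfaces.
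\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Throughout, $M$ is a connected $C^\infty$ manifold of dimension $n\ge1$, without boundary and not necessarily compact, and $\tM$ is its universal cover. The group $\Diff(M)$ of $C^\infty$ diffeomorphisms carries the topology of $C^\infty$ convergence on compact sets. Given a subgroup $G\subset\Diff(M)$, we write $\overline G$ for its closure and $\widehat G\subset\Diff(\tM)$ for the group of all lifts of elements of $\overline G$. The group $G$ is arbitrary. In particular, it may be finitely generated, and it need not contain a flow. The free group of rank two is denoted by $\FF$.

Our main result is the following alternative.

\begin{theorem}\label{thm:main}
Let $G\subset\Diff(M)$ be a subgroup such that $\overline G$ is transitive on $M$. Then at least one of the following holds.
\begin{itemize}
\item[(i)] There are an open subgroup $U\subset\widehat G$ and a surjective submersion $\pi\colon\tM\to B$ whose fibres are simply connected and are permuted by $U$. Here either $B=\R$, or $B=\C$ and $U$ acts on $B$ by maps $\zeta\mapsto\lambda\zeta+\mu$.
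\item[(ii)] $G$ contains $\FF$.
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor:main}
Let $G$ be a subgroup of $\Diff(M)$.
\begin{itemize}
\item[(a)] If $M$ is compact, $\pi_1(M)$ is finite, and $\overline G$ is transitive, then $G$ contains $\FF$.
\item[(b)] If $n\ge2$ and $\overline G$ is doubly transitive, then either $G$ contains $\FF$, or a diffeomorphism $M\cong\R^2$ identifies $\overline G$ with the group of all similarities or of all direct similarities. In the latter case $G$ is solvable.
\end{itemize}
\end{corollary}

If $G$ itself is transitive, then Theorem~\ref{thm:main} can be iterated. In the absence of free subgroups, $M$ then has the two basic topological properties of a homogeneous space of a connected solvable Lie group.

\begin{theorem}\label{thm:top}
Let $G\subset\Diff(M)$ be transitive. Then either $G$ contains $\FF$, or $\pi_1(M)$ is solvable and $\tM$ is diffeomorphic to $\R^n$.
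\end{theorem}

Let us describe the context. By Tits' theorem \cite{Tits}, a linear group in characteristic zero is virtually solvable or contains $\FF$; see \cite{BG} for dense subgroups of Lie groups. The alternative fails for smooth diffeomorphisms, as Thompson's group shows \cite{BS,GhS}. A substitute is known on the circle \cite{Mar}. Notice that transitivity of $\overline G$ cannot be weakened to minimality in our results, since the odd-dimensional spheres carry minimal diffeomorphisms \cite{FH}.

In algebraic geometry the Tits alternative was established for the automorphisms of the affine plane and for the plane Cremona group \cite{Lam,Can}. Arzhantsev and Zaidenberg proved that a group generated by finitely many root subgroups of a toric affine variety is unipotent or contains $\FF$ \cite{AZ1}. They obtained the same for groups generated by finitely many $\mathbb G_a$-subgroups on complex affine surfaces \cite{AZ2}. For the solvable side of this alternative see \cite{KZ,CKRS}.

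Our starting point is Conjecture~1 of \cite{AZ1}. It predicts that, on any affine variety, a group generated by $\mathbb G_a$-subgroups which is doubly transitive on an orbit contains $\FF$. The authors of \cite{AZ1} raise the same problem in other categories. In particular, following their referee, they ask whether every highly transitive group of homeomorphisms of a compact manifold contains $\FF$. Corollary~\ref{cor:main}(b) solves the problem in the smooth, real analytic and holomorphic categories, with no assumption on the generators. Since only the closure of $G$ has to be doubly transitive, the conjecture itself follows too, even over countable fields.

\begin{corollary}\label{cor:alg}
Let $X$ be an affine variety over an algebraically closed field of characteristic zero, and let $G\subset\Aut(X)$ be generated by $\mathbb G_a$-subgroups. If $G$ is doubly transitive on an orbit of positive dimension, then $G$ contains $\FF$.
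\end{corollary}

For homeomorphisms we obtain the following by a different method.

\begin{theorem}\label{thm:surf}
Every $6$-transitive group of homeomorphisms of a compact surface contains $\FF$.
\end{theorem}

We do not settle the question for homeomorphisms in dimension $n\ge3$.

The proof of Theorem~\ref{thm:main} goes as follows. We take the closures of orbits in the frame bundles of all orders and obtain a transitive Lie algebra of formal vector fields. This is a topological analog of Malgrange's envelope \cite{Mal}, which is built from Zariski closures. Transversally to a suitable invariant foliation the algebra is primitive, so Cartan's classification applies. The main difficulty is that the algebra only records jets at a point, while a free subgroup requires control of infinitely many words. We show that long products of finitely many elements, once rescaled, approximate the flows of polynomial vector fields. These flows produce a ping-pong on families of discs. The ping-pong is stable under perturbation, and so it passes from $\overline G$ to $G$. The idea of finding flows in the closure of a pseudogroup by rescaling goes back to Shcherbakov and Nakai; see \cite{Nak,LR}. In our situation the rescaling does not belong to the group, and there may be no contracting element.

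Section~\ref{sec:prelim} contains preliminaries. The Lie algebra is constructed in Section~\ref{sec:Lie}, and Theorem~\ref{thm:main} is proved in Section~\ref{sec:TA}. The remaining statements are proved in Section~\ref{sec:trans}.

\section{Preliminaries on homogeneous manifolds}\label{sec:prelim}

\subsection{Homogeneity}
Manifolds are Hausdorff and second countable, and simply connected spaces are connected. The group $\Diff(Y)$ of a manifold $Y$ is Polish. In this section $Y$ is connected, and $U$ is a Polish group acting transitively on $Y$ through a continuous homomorphism $U\to\Diff(Y)$. We use two known theorems.

\begin{itemize}
\item[(E)] (Effros \cite{Eff}.) The orbit maps $U\to Y$ are open. Thus, if $y_i\to y$, then $y_i=h_iy$ for some $h_i\to1$ in $U$. Every open subgroup of $U$ has open orbits, and so is transitive.
\item[(S)] (\cite{RSS}, \cite[Thm.~B]{Wil}.) Let $Z$ be a locally closed subset of a manifold $W$. If the diffeomorphisms of $W$ preserving $Z$ act transitively on $Z$, then $Z$ is a $C^\infty$ submanifold.
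\end{itemize}

\begin{lemma}\label{lem:section}
Let $W\to Y$ be a smooth fibre bundle on which $U$ acts continuously by smooth automorphisms over its action on $Y$. Then a point of $W_y$ fixed by the stabilizer $U_y$ lies on a unique invariant section, and this section is smooth.
\end{lemma}

\begin{proof}
The section is continuous by (E), so its graph is a submanifold by (S). The projection of the graph to $Y$ is bijective and, being equivariant, has constant rank. Hence it is a diffeomorphism.
\end{proof}

\subsection{Invariant foliations}

\begin{lemma}\label{lem:fol}
Let $\cF$ be a $U$-invariant foliation of $Y$.
\begin{itemize}
\item[(a)] All leaves have trivial holonomy.
\item[(b)] The closures of the leaves are the leaves of a $U$-invariant foliation.
\item[(c)] If the leaves are closed, then they are the fibres of a submersion onto a manifold.
\end{itemize}
\end{lemma}

\begin{proof}
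(a) Every foliation has a leaf with trivial holonomy \cite{EMT}, and $U$ permutes the leaves transitively.

(b) Let $z=\lim z_i$, where $z_i$ lies on the leaf $\cF_y$. Choose $h_i\to1$ with $h_iz_i=z$. Then $h_iy\in\cF_z$, so $y\in\overline{\cF_z}$. Hence the closures of the leaves form an invariant partition. They are submanifolds by (S), and their tangent spaces form a smooth distribution by Lemma~\ref{lem:section}.

(c) Let $y_i\to y$ and $y_i'\to y'$, where $y_i'\in\cF_{y_i}$. Choose $h_i\to1$ with $h_iy_i=y$. Then $h_iy_i'\in\cF_y$, so $y'\in\cF_y$. Thus the leaf space is Hausdorff. Suppose moreover that $y=y'$. A closed leaf is embedded, so $h_iy_i'$ lies in the plaque of $y$ for large $i$. Then $y_i'$ lies in the plaque of $y_i$. Hence small transversals inject into the leaf space, and they provide its charts.
\end{proof}

The next lemma is Novikov's vanishing cycle argument \cite{Nov}.

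\begin{lemma}\label{lem:Nov}
Let $W$ be a simply connected manifold and $\pi\colon W\to\R$ a surjective submersion with connected fibres $W_t$. Assume that whenever $t_i\to t$ there are diffeomorphisms $h_i\to\id$ with $h_i(W_t)=W_{t_i}$. Then the fibres are simply connected.
\end{lemma}

\begin{proof}
Call a loop in a fibre \emph{trivial} if it is contractible in that fibre. If loops $c_i\subset W_{t_i}$ converge to $c\subset W_t$, then $h_i^{-1}c_i$ is homotopic to $c$ in $W_t$ for large $i$. So triviality is an open and closed condition.

Fill a given loop in a fibre by a smooth disc. We may assume that $\pi$ induces on the disc a Morse function with distinct critical values and no critical point on the boundary. We show that every regular level circle is trivial, by induction on the number of critical points it encloses. Move the circle inwards through level circles. If it shrinks to an extremum, it is trivial. Otherwise it reaches a figure eight. Three families of level circles accumulate there, on loops $a$, $b$ and $ab$. The two families other than ours enclose fewer critical points. Hence two of these three loops are trivial, and so is the third.
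\end{proof}

\begin{lemma}\label{lem:fibr}
Assume $Y$ is simply connected.
\begin{itemize}
\item[(a)] The leaves of a $U$-invariant foliation of codimension one are simply connected, and they are the fibres of a submersion onto $\R$.
\item[(b)] Let $\pi\colon Y\to\C$ be a submersion which is equivariant for a homomorphism $U\to\Aff(\C)$. Suppose some $h\in U$ induces a nontrivial map fixing a point of $\pi(Y)$. Then $\pi$ is surjective and its fibres are simply connected.
\end{itemize}
\end{lemma}

\begin{proof}
(a) By Haefliger's theorem \cite{Hae}, a null-homotopic closed transversal forces nontrivial holonomy. So there is no closed transversal. The foliation is coorientable, hence every leaf meets every transversal arc at most once, and the leaves are closed. By Lemma~\ref{lem:fol}(c) the leaf space is a $1$-manifold, and it is simply connected because $Y$ is. Now apply (E) and Lemma~\ref{lem:Nov}.

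(b) We may assume that $h$ induces $\zeta\mapsto\lambda\zeta$ with $\lambda\ne1$, and that $\pi(y)=0$. For $g\in U$ the commutator $ghg^{-1}h^{-1}$ induces the translation by $(1-\lambda)\pi(gy)$. By (E), the translation by any small vector $v$ is induced by some $t_v\in U$, where $t_v\to1$ as $v\to0$. In particular, all translations are induced by elements of $U$.

By Lemma~\ref{lem:fol}(c) the components of the fibres form a connected surface $B'$, with a local diffeomorphism $B'\to\C$. Give $B'$ the induced flat metric. For $b\in B'$ and small $v$, the segment issuing from $b$ with vector $v$ ends at $t_v(b)$. The iterates of $t_v$ extend it to an infinite ray. So $B'$ is complete, and $B'\to\C$ is a covering, hence a bijection. Thus $\pi$ is surjective with connected fibres. Apply Lemma~\ref{lem:Nov} to $\operatorname{Re}\pi$ on $Y$, and then to $\operatorname{Im}\pi$ on $\{\operatorname{Re}\pi=0\}$, using the $t_v$ with real and imaginary $v$, respectively.
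\end{proof}

\subsection{Primitive Lie algebras}
Let $L$ be a Lie algebra of real formal vector fields at $0\in\R^q$, and let $L_0$ be the subalgebra of fields vanishing at $0$. One calls $L$ \emph{transitive} if $\dim L/L_0=q$. In this case $L_0$ contains no nonzero ideal of $L$. A transitive algebra is \emph{primitive} if $L_0$ is a maximal subalgebra.

We need the following consequence of Cartan's classification \cite{Car}, whose real case is proved in \cite{MT,Shn}. Recall that isomorphisms of transitive pairs $(L,L_0)$ are induced by formal changes of coordinates \cite{GuS}.

\begin{theorem}\label{thm:Cartan}
Let $L$ be primitive, infinite-dimensional, and closed in the formal topology. Then, after a formal change of coordinates, one of the following holds:
\begin{itemize}
\item[(a)] $q=1$;
\item[(b)] $\R^q=\C$, and $L$ consists of all formal holomorphic vector fields;
\item[(c)] $\R^q=\K^\ell$, where $\K=\R$ or $\C$ and $\ell\ge2$, and $L$ contains the algebra $\fs$ of all $\K$-polynomial fields preserving the standard volume form, the standard symplectic form, or the standard contact structure. In the last case $L$ preserves the contact structure.
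\end{itemize}
\end{theorem}

\section{The Lie algebra of a transitive group}\label{sec:Lie}

\noindent{\bf Convention.} From now on $\overline G$ is transitive on $M$. We let $H=\widehat G$, and we denote by $\Gamma$ the group of lifts of elements of $G$ and by $D$ the deck group. Then $H$ is closed in $\Diff(\tM)$ and transitive, $\Gamma$ is dense in $H$, and $\Gamma/D=G$. The letters $U,U'$ stand for open subgroups of $H$. They are transitive on $\tM$, and $\Gamma\cap U$ is dense in $U$. Since $D$ is discrete and normal in $H$, each of its elements commutes with an open subgroup. We fix a point $x\in\tM$.

\subsection{Closures of orbits in frame bundles}
Let $\Fr^k$ be the principal bundle of $k$-jets at $0$ of local diffeomorphisms $\R^n\to\tM$. A chart at $x$ gives compatible frames $u_k\in\Fr^k$. A vector field $\xi$ has a natural lift $\xi^{(k)}$ to $\Fr^k$. The map $\xi\mapsto\xi^{(k)}(u_k)$ identifies the space of $k$-jets of vector fields at $x$ with $T_{u_k}\Fr^k$.

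Let $P^k(U)$ be the closure of the orbit $Uu_k$, and let $K^k(U)$ be the closure of the group of $k$-jets of elements of $U_x$.

\begin{lemma}\label{lem:bundle}
The set $P^k(U)$ is a smooth principal $K^k(U)$-subbundle of $\Fr^k$.
\end{lemma}

\begin{proof}
Let $h_iu_k\to p$, where $h_i\in U$ and $p$ lies over $x$. Choose $g_i\to1$ in $U$ with $g_ix=h_ix$. Then $g_i^{-1}h_i\in U_x$ and $g_i^{-1}h_iu_k\to p$. So the fibre over $x$ is $u_kK^k(U)$, and $P^k(U)$ is an orbit of $U\times K^k(U)$. By (S) it is a submanifold. Its projection to $\tM$ is surjective of constant rank, hence a submersion.
\end{proof}

\begin{definition}
We let $L$ be the space of formal vector fields $\xi$ at $x$ such that $j^k\xi\in T_{u_k}P^k(U)$ for all $k$ and all $U$.
\end{definition}

The space $L$ is closed. It is invariant under $H_x$, since conjugation permutes the open subgroups. For fixed $k$ there is a smallest one among the spaces $T_{u_k}P^k(U)$, and $L$ is the inverse limit of these finite-dimensional spaces. By the Mittag-Leffler property, for every $k$ there are $m\ge k$ and an arbitrarily small $U$ such that
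\begin{equation}\label{eq:ML}
j^kL\ \text{ is the image of }\ T_{u_m}P^m(U).
\end{equation}
For $k=0$ this shows that the values at $x$ of the fields in $L$ fill $T_x\tM$. We represent a formal field by any smooth field with the given Taylor series.

\begin{lemma}\label{lem:tangent}
Let $W\to\tM$ be a natural bundle of finite order, $Z\subset W$ a $U$-invariant submanifold, and $a\in Z$ a point over $x$. Then the lift to $W$ of any $\xi\in L$ is tangent to $Z$ to infinite order at $a$. In particular, $L$ is a transitive Lie algebra, and it preserves the Taylor series at $x$ of every smooth $U$-invariant section of $W$.
\end{lemma}

\begin{proof}
Fix $r$. The $r$-jets of submanifolds of $W$ form a natural bundle $W'$ of some order $k$. The $r$-jets of $Z$ form a $U$-invariant submanifold $Z'\subset W'$. Let $a'\in Z'$ be the jet at $a$. Consider the smooth map
\[\Fr^k\to W',\qquad \varphi u_k\mapsto\varphi a',\]
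where $\varphi$ is a local diffeomorphism defined near $x$. It sends $Uu_k$ into $Z'$. As $Z'$ is locally closed, it sends a neighborhood of $u_k$ in $P^k(U)$ into $Z'$. So the lift of $\xi$ to $W'$ is tangent to $Z'$ at $a'$. This says that the normal component along $Z$ of the lift to $W$ has zero $r$-jet at $a$.

Taking $Z=P^k(U)$, we see that $[\xi,\eta]^{(k)}=[\xi^{(k)},\eta^{(k)}]$ is tangent to $P^k(U)$ at $u_k$ for $\xi,\eta\in L$. For the last assertion take for $Z$ the graph of the section.
\end{proof}

\begin{lemma}\label{lem:extend}
Suppose that a subspace of $T_x\tM$, or a quotient of $T_x\tM$ together with a complex structure, is invariant under the linear parts of the fields in $L_0$. Then it extends to a smooth field on $\tM$ invariant under an open subgroup.
\end{lemma}

\begin{proof}
Choose $m$ and $U$ as in \eqref{eq:ML} for $k=1$, and let $K^\circ$ be the identity component of $K^m(U)$. The covering $P^m(U)/K^\circ\to\tM$ is trivial. So the component of $u_m$ in $P^m(U)$ has fibre $u_mK^\circ$ over $x$. The stabilizer $U'\subset U$ of this component is open, and the $m$-jets of $U'_x$ lie in $K^\circ$. By \eqref{eq:ML}, the Lie algebra of $K^\circ$ has the same linear parts as $L_0$. Hence $U_x'$ fixes the given object, and Lemma~\ref{lem:section} applies.
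\end{proof}

\subsection{The transversal algebra}\label{ss:transversal}
Let $\cF$ be a $U$-invariant foliation of $\tM$ of codimension $q$, with normal bundle $\nu$. We allow the foliation by points. Choose coordinates $(w,z)$ at $x$, with $z\in\R^q$, in which the plaques are the levels of $z$. By Lemma~\ref{lem:tangent} the $z$-component $\bar\xi$ of any $\xi\in L$ depends only on $z$. The fields $\bar\xi$ form a transitive Lie algebra $\bar L$, which we call the \emph{transversal algebra} of $\cF$. It is closed, because $L$ is linearly compact. The preimage of $\bar L_0$ is the subalgebra
\[L_{\cF}=\{\xi\in L\mid\xi(x)\in T_x\cF\}.\]
Thus $\bar L$ is primitive if and only if $L_{\cF}$ is maximal in $L$.

\begin{lemma}\label{lem:primitive}
There is a foliation of codimension $q\ge1$, invariant under an open subgroup, whose transversal algebra is primitive.
\end{lemma}

\begin{proof}
Let $L'\supset L_0$ be a maximal proper subalgebra of $L$. The space of values at $x$ of the fields in $L'$ is invariant under the linear parts of $L_0$. By Lemma~\ref{lem:extend} it extends to a distribution $E$ invariant under some $U$. Let $\omega$ be a local $1$-form vanishing on $E$. For $\xi,\eta\in L'$ we have
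\[d\omega(\xi,\eta)=(\mathcal L_\xi\omega)(\eta)-(\mathcal L_\eta\omega)(\xi)+\omega([\xi,\eta]).\]
At $x$ the first two terms vanish by Lemma~\ref{lem:tangent}, and the third vanishes since $[\xi,\eta]\in L'$. So the Frobenius condition holds at $x$, and by homogeneity everywhere. The resulting foliation has $L_{\cF}=L'$.
\end{proof}

Let $T=\{w=0\}$, viewed as a neighborhood of $0$ in $\R^q$.

\begin{definition}
A diffeomorphism between open subsets of $T$ \emph{represents} an element $h\in U$ if locally it is $h|_T$ followed by a holonomy transport along the leaves. We let $\cG$ be the group of germs $(T,0)\to(T,0)$ which represent elements of $U$.
\end{definition}

Products and inverses of representatives represent the corresponding products and inverses. If $\varphi$ represents $h$ near $0$ and $h_i\to h$, then for large $i$ the $h_i$ have representatives converging to $\varphi$ on a fixed neighborhood of $0$.

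\begin{lemma}\label{lem:rep}
\begin{itemize}
\item[(a)] A representative of an element of $D\cap U$ is the identity near each of its fixed points.
\item[(b)] The Lie algebra of the closure of $j^k\cG$ in the group of $k$-jets contains $j^k\bar L_0$.
\item[(c)] Let $\kappa$ be a subspace of $\nu_x$, or a complex structure on $\nu_x$, which is invariant under the linear parts of $\bar L_0$. After shrinking $U$, it extends to a smooth field invariant under $U$ and under holonomy. In particular, all representatives preserve this field.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Such a representative is a holonomy transformation of the induced foliation of $\tM/(D\cap U)$. Apply Lemma~\ref{lem:fol}(a) to the action of $U$ on this quotient.

(b) Let $P'\subset P^k(U)$ be the submanifold of frames near $u_k$ based on the plaque $\{z=0\}$. To $p=\varphi u_k\in P'$ assign the $k$-jet $\bar p$ at $0$ of $z\circ\varphi|_T$. By Lemma~\ref{lem:bundle}, $p$ is a limit of frames $h_iu_k$, $h_i\in U$, having the same base point as $p$. So $\bar p$ lies in the closure of $j^k\cG$. For $\xi\in L_{\cF}$ the vector $j^k\xi$ is tangent to $P'$, and the derivative of $p\mapsto\bar p$ sends it to $j^k\bar\xi$.

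(c) Lemma~\ref{lem:extend} gives an invariant extension, which we view as a function $\kappa(w,z)$. It is preserved by any $\xi\in L_{\cF}$. So its derivative along $\xi(x)$ equals the variation of $\kappa(x)$ under the linear part of $\bar\xi$, which is zero. Thus the derivative of $\kappa$ along the leaves vanishes at $x$, and by homogeneity everywhere.
\end{proof}

\section{Tits' type alternative for groups with transitive closure}\label{sec:TA}

In this section $\cF$ is a $U$-invariant foliation of codimension $q\ge1$ whose transversal algebra $\bar L$ is primitive. We treat in turn cases (c) and (b) of Theorem~\ref{thm:Cartan}, and then the finite-dimensional case.

\subsection{Rescaling and ping-pong}

\begin{proposition}\label{prop:pingpong}
If $\bar L$ is as in Theorem~\ref{thm:Cartan}{\rm(c)}, then $G$ contains $\FF$.
\end{proposition}

\begin{proof}
By Borel's lemma the formal change of coordinates is the Taylor series of a smooth one. So we may assume that $\fs\subset\bar L$. In the volume and symplectic cases put $\delta_r(z)=rz$ for $r>0$. In the contact case write $z=(z',z'',z_\ell)$, with contact form $dz_\ell-z'\cdot dz''$, and put
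\[\delta_r(z)=(rz',rz'',r^2z_\ell).\]
In this case we shrink $U$ so that the differentials of the germs in $\cG$ preserve $\{z_\ell=0\}$, see Lemma~\ref{lem:rep}(c).

For a map $\varphi$ we write $\varphi_{[r]}=\delta_r^{-1}\varphi\delta_r$. A field $\xi$ is \emph{homogeneous of degree $j$} if $\delta_r^*\xi=r^j\xi$. This defines a grading of $\fs$. Let $\cP$ be the set of finite compositions of the time-one maps $\exp\xi$, where $\xi\in\fs$ is homogeneous of positive degree. Each element of $\cP$ is a diffeomorphism between open subsets of $\R^q$.

\medskip
\noindent{\bf Claim 1.} \emph{Let $\varphi\in\cP$, let $Q$ be a compact subset of its domain, and let $\varepsilon>0$. For every sufficiently small $r$ there is a representative $\psi$ of an element of $\Gamma\cap U$, defined near $\delta_r(Q)$, such that $\psi_{[r]}$ is $\varepsilon$-close to $\varphi$ in $C^1(Q)$.}

\medskip
\noindent\emph{Proof of Claim 1.} It suffices to treat $\varphi=\exp\xi$, where $\xi$ has degree $j\ge1$. Let $k=j+2$ and let $A$ be the closure of $j^k\cG$. By Lemma~\ref{lem:rep}(b) the jet $a=j^k\exp\xi$ lies in $A$.

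Let $C$ be a small compact neighborhood of $1$ in $A$. For every $e\in C$ there is $g\in\cG$ such that $(j^kg)\,e\,a^{-1}$ is interior to $C$, and the same $g$ serves for all nearby $e$. By compactness a finite set $\Sigma\subset\cG$ serves for all of $C$. Starting with $e_0=1$, we obtain sequences $g_i\in\Sigma$ and
\[e_i=(j^kg_i)\,e_{i-1}\,a^{-1}\in C.\]
View the $e_i$ as polynomial maps of degree at most $k$, and let $\chi_i=e_i^{-1}g_ie_{i-1}$. The maps $\chi_i$ belong to a compact family of smooth maps on a fixed neighborhood of $0$, and all of them have $k$-jet $a$. Taylor's formula gives
\[(\chi_i)_{[r]}=\exp(r^j\xi)+O(r^{k-1})=\id+r^j\xi+O(r^{j+1}).\]
This estimate holds in $C^1$ on compact sets, uniformly in $i$.

Let $m=\lfloor r^{-j}\rfloor$. The composition $(\chi_m\cdots\chi_1)_{[r]}$ is an Euler scheme with step $r^j$ and error $o(r^j)$ per step, both for the flow of $\xi$ and for its variational equation. Hence it converges to $\exp\xi$ in $C^1(Q)$ as $r\to0$, and the partial compositions stay bounded on $Q$. We have
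\[g_i\cdots g_1=e_i\chi_i\cdots\chi_1.\]
No negative power of $r$ occurs in $(e_i)_{[r]}$; in the contact case this is because the linear part of $e_i$ preserves $\{z_\ell=0\}$. So $(e_i)_{[r]}$ is as close to the identity as we wish, uniformly in $i$ and $r\le1$, provided $C$ is small. It follows that $g_m\cdots g_1$ is defined near $\delta_r(Q)$ and gives the required approximation. It represents an element of $U$. Finally, keeping $r$ and $m$ fixed, replace each $g\in\Sigma$ by a sufficiently close representative of an element of $\Gamma\cap U$. \qed

\medskip
Let $\Lambda$ be the connected linear group whose Lie algebra consists of the linear parts of the fields in $\fs$ vanishing at $0$. The translations act simply transitively on $\K^\ell$, preserve $\fs$, and are generated by fields in $\fs$. In the contact case we mean the Heisenberg translations
\[z\mapsto(z'+a',\,z''+a'',\,z_\ell+a_\ell+a'\cdot z'').\]
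Let $\theta(z)$ be the differential at $0$ of the translation taking $0$ to $z$, and put
\[\Omega=\{\theta(z)\lambda\mid z\in\K^\ell,\ \lambda\in\Lambda\}.\]
This is a bundle of frames with connected fibres. The lifts of the fields in $\fs$ are tangent to $\Omega$ and fill each of its tangent spaces. Indeed, this is clear at $\theta(0)$, and it follows elsewhere by invariance.

\medskip
\noindent{\bf Claim 2.} \emph{Let $\Omega_m\subset\Omega^m$ consist of the $m$-tuples of frames based at distinct nonzero points. Then any element of $\Omega_m$ can be sent to any other by an element of $\cP$.}

\medskip
\noindent\emph{Proof of Claim 2.} The fields in $\fs$ are the values of a first order linear differential operator on arbitrary polynomial potentials. These are $(\ell-2)$-forms, Hamiltonians, or contact Hamiltonians, respectively. By the Chinese remainder theorem we can prescribe the $2$-jets of a potential at $m$ distinct nonzero points, while making it vanish to order five at $0$. The corresponding field is a sum of homogeneous fields of positive degree. So these homogeneous fields span every tangent space of $\Omega_m$, and the orbits of $\cP$ in $\Omega_m$ are open. Since $q\ge2$, the manifold $\Omega_m$ is connected. \qed

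\medskip
The group $\Lambda$ contains a hyperbolic matrix $\lambda$ whose unstable and stable subspaces $V^u$, $V^s$ are both nonzero. In the three cases we can take
\[\operatorname{diag}(2^{\ell-1},\tfrac12,\ldots,\tfrac12),\qquad(z',z'')\mapsto(2z',\tfrac12z''),\qquad z\mapsto(2z',\tfrac14z'',\tfrac12z_\ell).\]
Choose distinct nonzero points $p_+,p_-$. By Claim~2 there is $f\in\cP$ which sends the frames $\theta(p_\pm)$ to $\theta(p_\pm)\lambda^{\pm1}$. For each sign $\sigma$, the map $f^\sigma$ has a hyperbolic fixed point at $p_\sigma$. Its local unstable and stable manifolds $A_\sigma$ and $B_\sigma$ are tangent to $\theta(p_\sigma)V^u$ and $\theta(p_\sigma)V^s$, respectively.

Take disjoint small coordinate boxes $\Delta^u\times\Delta^s$ centered at the points $p_\sigma$, where $\Delta^u,\Delta^s$ are closed unit balls, such that $A_\sigma=\Delta^u\times0$ and $B_\sigma=0\times\Delta^s$. Let $\cD_\sigma(\varepsilon)$ be the set of graphs of maps $\Delta^u\to\Delta^s$ whose norm and Lipschitz constant are at most $\varepsilon$. This set is convex, and it is compact in the uniform topology.

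We say that a map $\varphi$ \emph{carries} $\cD_\sigma(\varepsilon)$ into $\cD_\tau(\varepsilon')$ if every disc $Z\in\cD_\sigma(\varepsilon)$ has a subset $Z'$, disjoint from $\partial Z$, such that $\varphi(Z')$ belongs to $\cD_\tau(\varepsilon')$ and depends continuously on $Z$.

\medskip
\noindent{\bf Claim 3.} \emph{There are $h\in\cP$, $\varepsilon>0$ and $N\ge1$ such that, for all signs $\sigma,\tau$,
\begin{itemize}
\item $f^{\tau N}$ carries $\cD_\tau(\varepsilon)$ into itself;
\item both $f^{\tau N}h$ and $f^{\tau N}h^{-1}$ carry $\cD_\sigma(\varepsilon)$ into $\cD_\tau(\varepsilon)$.
\end{itemize}
These properties persist under $C^1$-small perturbations of $f$ and $h$ on suitable compact subsets of their domains.}

\medskip
\noindent\emph{Proof of Claim 3.} Choose sixteen distinct nonzero points $a^\pm_{\sigma\tau}\in A_\sigma$ and $b^\pm_{\sigma\tau}\in B_\tau$, close to $p_\sigma$ and $p_\tau$, respectively. By Claim~2 there is $h\in\cP$ such that $h^{\pm1}$ sends $\theta(a^\pm_{\sigma\tau})$ to $\theta(b^\pm_{\sigma\tau})$. In these frames the tangent spaces of $A_\sigma$ and $B_\tau$ are close to $V^u$ and $V^s$. So $h^{\pm1}(A_\sigma)$ meets $B_\tau$ transversally at $b^\pm_{\sigma\tau}$.

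We use the graph transform and the inclination lemma, see \cite[Ch.~2]{PM}. If the boxes and $\varepsilon_0$ are small, then $f^\tau$ carries $\cD_\tau(\varepsilon_0)$ into itself. Moreover, for every $\varepsilon>0$ all its high iterates carry $\cD_\tau(\varepsilon_0)$ into $\cD_\tau(\varepsilon/2)$.

By transversality there is $N_0$ such that $f^{\tau N_0}h^{\pm1}$ maps a small neighborhood of $a^\pm_{\sigma\tau}$ in $A_\sigma$ onto a graph of $C^1$-norm less than $\varepsilon_0/2$ over a ball slightly larger than $\Delta^u$. By the Lipschitz inverse function theorem, this map carries $\cD_\sigma(\varepsilon)$ into $\cD_\tau(\varepsilon_0)$ for small $\varepsilon\le\varepsilon_0$. Fix such an $\varepsilon$. For large $N$, each of the finitely many maps in the claim then produces graphs in $\cD_\tau(\varepsilon/2)$ which extend over a ball larger than $\Delta^u$. The Lipschitz inverse function theorem now gives the persistence as well. \qed

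\medskip
By Claim~1 there are elements $\tilde f,\tilde h\in\Gamma\cap U$ with representatives which, after conjugation by one and the same $\delta_r$, have the properties of $f,h$ in Claim~3. Put
\[\alpha=\tilde f^N,\qquad\beta=\tilde h\alpha\tilde h^{-1}.\]
We show that no nontrivial reduced word in $\alpha,\beta$ lies in $D$. Up to conjugation such a word is $\alpha^{m_1}$ or
\[(\alpha^{m_1}\tilde h)(\alpha^{m_2}\tilde h^{-1})\cdots(\alpha^{m_{2l-1}}\tilde h)(\alpha^{m_{2l}}\tilde h^{-1}),\]
where all $m_i\ne0$. Let $\sigma$ be the sign of $m_1$. By Claim~3 the word has a rescaled representative $\varphi$ which carries $\cD_\sigma(\varepsilon)$ into itself. By Schauder's theorem there is a disc $Z$ with $\varphi(Z')=Z$. By Brouwer's theorem the map $\varphi^{-1}\colon Z\to Z'\subset Z$ has a fixed point.

If the word lay in $D$, then by Lemma~\ref{lem:rep}(a) the fixed points of this map would form an open and closed subset of $Z$. This would give $Z'=Z$, a contradiction. Hence $\alpha$ and $\beta$ freely generate a free subgroup of $\Gamma/D=G$.
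\end{proof}

\subsection{One complex variable}

\begin{proposition}\label{prop:holo}
The algebra $\bar L$ cannot be as in Theorem~\ref{thm:Cartan}{\rm(b)}.
\end{proposition}

\begin{proof}
Suppose it is. By Lemma~\ref{lem:rep}(c) and the existence of isothermal coordinates, we may assume that $\cF$ is transversally holomorphic and that all representatives are holomorphic. We show that in some coordinate all germs in $\cG$ are M\"obius transformations. The closure of $j^3\cG$ then has real dimension at most $4$. This contradicts Lemma~\ref{lem:rep}(b), because $\dim j^3\bar L_0=6$.

Since $L_{\cF}$ is maximal, Lemma~\ref{lem:fol}(b) shows that the leaves are all closed or all dense. If they are closed, then $U$ acts by automorphisms of the Riemann surface $\tM/\cF$, and a uniformizing coordinate has the required property.

Let the leaves be dense. Choose a holomorphic coordinate $\zeta$ on $T$ whose range contains the closed unit disc, and let $\|\cdot\|_\rho$ be the supremum over $\{|\zeta|\le\rho\}$. An element $h\in U$ close to $1$ has a representative $\bar h$ close to the identity on the unit disc. Given a holonomy germ $\gamma$, there is a neighborhood of its source on which $\bar h\gamma=\gamma\bar h$ for all $h$ close enough to $1$. By density, finitely many such neighborhoods, each mapped by the corresponding $\gamma$ into $\{|\zeta|<1/2\}$, cover the closed unit disc. Hence there is a constant $c$ such that
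\[\|\bar h-\id\|_1\le c\,\|\bar h-\id\|_{1/2}\]
for all $h$ close to $1$.

By (E) there are $h_i\to1$ with $\bar h_i\neq\id$. By Montel's theorem a subsequence of $(\bar h_i-\id)/\|\bar h_i-\id\|_{1/2}$ converges on the open unit disc to a nonzero holomorphic function $s$. The commutation relations show that the field $s\,\partial/\partial\zeta$ is invariant under holonomy. As the leaves are dense, this field has no zeros, and any holonomy invariant holomorphic field near $0$ is a constant multiple of it. The germs in $\cG$ normalize the holonomy pseudogroup, so they multiply this field by constants. They are therefore linear in a coordinate which straightens it.
\end{proof}

\subsection{Finite-dimensional transversal algebras}

\begin{proposition}\label{prop:finite}
Assume that $\bar L$ is finite-dimensional and $G$ does not contain $\FF$. Then $q\le2$, and $\cF$ is defined by a submersion $\pi\colon\tM\to\R^q$ which is equivariant for an affine action of $U$. If $q=2$, then the hypotheses of Lemma~\ref{lem:fibr}{\rm(b)} hold for an open subgroup of index at most two in $U$.
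\end{proposition}

\begin{proof}
For $y=hx$ with $h\in U$ put $\bar L_y=h_*\bar L$. This is a well defined space of formal sections of $\nu$ at $y$. Let $\fg$ be the space of smooth sections of $\nu$ whose Taylor series at every $y$ lies in $\bar L_y$. In foliated coordinates such sections are vector fields in $z$ alone. So $\fg$ is a Lie algebra, and $U$ acts on it by a representation $\varrho\colon U\to\Aut(\fg)$. Choose $k$ such that $j^k$ is injective on $\bar L$.

\medskip
\noindent{\bf Claim 1.} \emph{The Taylor expansion at $x$ is an isomorphism $\fg\cong\bar L$.}

\medskip
\noindent\emph{Proof of Claim 1.} By Lemma~\ref{lem:section} the spaces $j^i\bar L_y$ form a smooth subbundle $S^i$ of the jet bundle $J^i\nu$. Let $\xi\in L$. We assert that $j^i\bar\xi$ is a section of $S^i$ to infinite order at $x$. Indeed, choose $m$ and $U'\subset U$ as in \eqref{eq:ML} for the order $i$. The tangent spaces of $P^m(U')$ define a subbundle of $J^m(T\tM)$ which projects onto $S^i$. By Lemma~\ref{lem:tangent}, $j^m\xi$ is a section of this subbundle to infinite order at $x$.

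For $i=k$ the assertion shows that the inclusion $J^{k+1}\nu\subset J^1(J^k\nu)$ maps $S^{k+1}$ into $J^1S^k$, first at $x$ and then everywhere. So the inverse of the isomorphism $S^{k+1}\to S^k$ is a $U$-invariant linear connection on $S^k$. For $i=k+1$ the assertion shows that every vector of $S^k_x$ extends to a formal parallel section. Hence the curvature vanishes at $x$, and so everywhere.

As $\tM$ is simply connected, every vector of $S^k_x$ extends to a unique global parallel section. The $1$-jets of this section lie in $J^{k+1}\nu$, so it has the form $j^ks$. Formal parallel sections are determined by their initial values, hence $s\in\fg$. Conversely, $j^ks$ is parallel for every $s\in\fg$. \qed

\medskip
\noindent{\bf Claim 2.} \emph{For every $U'\subset U$, the Lie algebra of the closure of $\varrho(U')$ contains $\ad\fg$.}

\medskip
\noindent\emph{Proof of Claim 2.} Lift the sections $s\in\fg$ linearly to vector fields $\hat s$ on $\tM$, and identify $\fg$ with $S^k_x$. Consider the smooth map
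\[\Fr^{k+1}\to\operatorname{Hom}(\fg,J^k_x\nu),\qquad\varphi u_{k+1}\mapsto\bigl(s\mapsto j^k_x(\varphi^*\hat s\bmod T\cF)\bigr).\]
It sends $hu_{k+1}$ to $\varrho(h)^{-1}$ for $h\in U'$. So it sends a neighborhood of $u_{k+1}$ in $P^{k+1}(U')$ into the closure of $\varrho(U')$. Its derivative in the direction of $\xi\in L$ is $\ad\bar\xi$. \qed

\medskip
An element $d\in D\cap U$ commutes with some $U'$. By Claim~2, $\varrho(d)$ commutes with $\ad\fg$. So the image of $\Gamma\cap U$ in $\Aut(\ad\fg)$ is a quotient of a subgroup of $G$. By Tits' theorem this image is virtually solvable, and hence so is its closure. By Claim~2 again, $\ad(\ad\fg)$ is solvable. Therefore $\fg$ is solvable.

Let $V$ be a minimal nonzero ideal of $\fg$. It is abelian, and $\dim V\le2$ by Lie's theorem. Primitivity gives $\fg=V+\fg_0$, where $\fg_0\cong\bar L_0$. The centralizer of $V$ in $\fg_0$ is then an ideal of $\fg$, so it is zero. Thus $\fg=V\oplus\fg_0$ and $q=\dim V$. Moreover, $V$ is its own centralizer. Hence it is the only minimal ideal, and $U$ preserves it.

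A basis of $V$ is a frame of $\nu$ consisting of commuting transversal fields. The dual $1$-forms are closed. They integrate to a submersion $\pi\colon\tM\to V$ which defines $\cF$ and is equivariant for an affine action of $U$.

Let $q=2$. The solvable algebra $\fg/V$ acts irreducibly on $V$. So it acts by complex scalars for a complex structure on $V$, which is unique up to sign. An open subgroup of index at most two in $U$ preserves this structure. Since $\bar L_0\neq0$, Lemma~\ref{lem:rep}(b) shows that some element of this subgroup induces a nontrivial map fixing $\pi(x)$.
\end{proof}

\noindent{\bf Proof of Theorem~\ref{thm:main}.}
Assume that $G$ does not contain $\FF$, and take the foliation from Lemma~\ref{lem:primitive}. If $q=1$, apply Lemma~\ref{lem:fibr}(a). If $q\ge2$, then $\bar L$ is finite-dimensional by Theorem~\ref{thm:Cartan} and Propositions~\ref{prop:pingpong} and~\ref{prop:holo}. Now apply Proposition~\ref{prop:finite} and Lemma~\ref{lem:fibr}(b). \qed

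\section{Transitive actions}\label{sec:trans}

\subsection{Doubly transitive groups}\mbox{}

\smallskip
\noindent{\bf Proof of Corollary~\ref{cor:main}.}
Part (a) holds because the compact manifold $\tM$ cannot map onto $\R$ or $\C$.

For (b), assume that $G$ does not contain $\FF$, and take $U$ and $\pi$ as in Theorem~\ref{thm:main}(i). The projection $H\to\overline G$ is open. Apply (E) to the action of $\overline G$ on pairs of distinct points. It shows that a pair of points of $\tM$ with distinct images in $M$ has an open $U$-orbit in $\tM\times\tM$. Such a pair cannot lie in one fibre of $\pi$. So the fibres have dimension zero, and $\pi$ is a diffeomorphism.

As $n\ge2$, we get $\tM=\C$ and $U\subset\Aff(\C)$. The connected group $\Aff(\C)$ is simply transitive on pairs of distinct points, hence $U=\Aff(\C)$. This is the identity component of $H$, so $H$ normalizes it and consists of similarities. The discrete normal subgroup $D$ commutes with $\Aff(\C)$, and so is trivial. \qed

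\medskip
\noindent{\bf Proof of Corollary~\ref{cor:alg}.}
The orbit $O$ is locally closed \cite[Prop.~1.3]{AFKKZ}, smooth and irreducible. If $\dim O=1$, then $G$ acts on $O\cong\mathbb A^1$ by translations and is not doubly transitive. So $\dim O\ge2$.

Apply \cite[Prop.~1.5]{AFKKZ} to the action on $X\times X$. It gives $\mathbb G_a$-subgroups $U_1,\ldots,U_s$ of $G$ such that $U_1\cdots U_s$ sends a given pair of distinct points of $O$ to all such pairs. These data are defined over a countable algebraically closed subfield $\mathbf k_0$, which we embed in $\C$. Surjectivity of a morphism is unaffected by field extensions. So the groups $U_i(\C)$ generate a doubly transitive group on the connected manifold $O(\C)$, whose real dimension is at least $4$.

As $\mathbf k_0$ is dense in $\C$, the groups $U_i(\mathbf k_0)$ generate a dense subgroup of this group. This subgroup contains $\FF$ by Corollary~\ref{cor:main}(b), and it is a quotient of a subgroup of $G$. Hence $G$ contains $\FF$. \qed

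\subsection{The topology of the manifold}\mbox{}

\smallskip
\noindent{\bf Proof of Theorem~\ref{thm:top}.}
We assume that $G$ does not contain $\FF$ and use induction on $n$, the case $n=0$ being trivial. Take $U$ and $\pi$ as in Theorem~\ref{thm:main}(i). The group $\Gamma$ is transitive, but it need not permute the fibres of $\pi$. We therefore consider the $H$-invariant distribution
\[E=\bigcap_{h\in H}\ker d(\pi\circ h).\]
Finitely many of the maps $\pi\circ h$, say $\pi_1,\ldots,\pi_r$, suffice to define $E$ at $x$. After shrinking $U$, each $\pi_j$ is equivariant for an action of $U$ on $B$, which is affine if $B=\C$. Hence these maps define $E$ everywhere, and $E$ is integrable. Let $F$ be its leaf through $x$. We have $\dim F<n$.

We construct a chain of closed simply connected submanifolds
\[\tM=M_0\supset M_1\supset\ldots\supset M_l=F\]
such that the stabilizer $U_i$ of $M_i$ in $U$ is transitive on $M_i$. The groups $U_i$ are closed in $U$, hence Polish. Suppose $M_i\ne F$. Then some $\pi_j$ is non-constant on $M_i$, and it has constant rank there. There are three cases.
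\begin{itemize}
\item The rank is one. We apply Lemma~\ref{lem:fibr}(a) to the foliation defined by $\pi_j|_{M_i}$.
\item The rank is two, and the image of $U_i$ in $\Aff(\C)$ acts freely on the open set $\pi_j(M_i)$. Then this image preserves a line field on $\pi_j(M_i)$, which is smooth by Lemma~\ref{lem:section}. We apply Lemma~\ref{lem:fibr}(a) to its pullback.
\item The rank is two, and this action is not free. We apply Lemma~\ref{lem:fibr}(b).
\end{itemize}
In each case we get a submersion of $M_i$ onto $\R$ or $\C$ whose fibres are simply connected and are permuted transitively by $U_i$. Let $M_{i+1}$ be the fibre through $x$. It contains $F$.

In particular, $F$ is simply connected. Let $\Gamma_F$ and $D_F$ be its stabilizers in $\Gamma$ and $D$. Since $\Gamma$ is transitive and preserves $E$, the group $\Gamma_F/D_F\subset G$ is transitive on the manifold $F/D_F$. By induction, $F$ is diffeomorphic to a Euclidean space and $D_F$ is solvable. A surjective submersion whose fibres are diffeomorphic to a Euclidean space is a locally trivial bundle \cite[Cor.~31]{Mei}. Going up the chain, we conclude that $\tM\cong\R^n$.

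It remains to show that $D$ is solvable. We denote second derived subgroups by double primes.

\medskip
\noindent{\bf Claim.} \emph{One has $\pi_j\circ d=\pi_j$ for all $d\in D''$ and all $j$.}

\medskip
\noindent\emph{Proof of the Claim.} Let $d\in\Delta''$, where $\Delta\subset D$ is finitely generated. Choose $U'\subset U$ which commutes with $\Delta$ and preserves the orientation of the target of $\pi_j$. The group
\[N=\{h\in U'\mid hx\in\Delta x\}\]
maps onto $\Delta$ by the homomorphism $h\mapsto e^{-1}$, where $hx=ex$. It preserves the set $Y=\pi_j(\Delta x)$. It suffices to show that $N$ acts on $Y$ through a metabelian group. Indeed, then $\pi_j(dx)=\pi_j(x)$, and the equality of the two maps follows from their $U'$-equivariance.

If $B=\C$, this is clear. If $B=\R$ and $Y$ has no accumulation point, then $N$ acts on $Y$ through a cyclic group. Suppose that $Y$ accumulates at $t\in\R$. The group $U'_x$ fixes $Y$ pointwise. So its elements induce maps of $\R$ which are infinitely tangent to the identity at $t$. By Lemma~\ref{lem:section} the formula $\pi'(hx)=h(t)$ defines a smooth $U'$-equivariant map $\pi'\colon\tM\to\R$, which is a surjective submersion.

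Consider the foliation defined by $\pi'$. The groups $K^k(U')$ preserve the $k$-jet of $\pi'$ at $x$, so $L_0$ maps to zero in the transversal algebra. This algebra is therefore finite-dimensional, and it is primitive since $q=1$. By Lemma~\ref{lem:fibr}(a) the leaf space is a line, and $\pi'$ identifies it with $\R$. By Proposition~\ref{prop:finite} the action of $U'$ on it is affine in a suitable coordinate, hence metabelian. \qed

\medskip
Let $D_i$ be the stabilizer of $M_i$ in $D''$. By the Claim it permutes the fibres of the chosen submersion of $M_i$. If the base is $\C$, then it preserves each fibre. Let the base be $\R$. An element of $D_i$ commutes with an open subgroup of $U_i$, which is transitive on $M_i$. So if it preserves one fibre, it preserves all of them. Thus $D_{i+1}$ is normal in $D_i$, and the quotient acts freely on $\R$. By H\"older's theorem the quotient is abelian. Since $D_0=D''$ and $D_l\subset D_F$, the group $D$ is solvable. \qed

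\subsection{Homeomorphisms of surfaces}
Let $\Sigma$ be a closed connected orientable surface with finitely many punctures, such that $\chi(\Sigma)<0$. Let $\Mod(\Sigma)$ be the group of isotopy classes of its orientation preserving homeomorphisms. We use Ivanov's theorem \cite{Iv}: a subgroup of $\Mod(\Sigma)$ which preserves no nonempty essential multicurve is finite, is virtually infinite cyclic, or contains $\FF$.

\begin{lemma}\label{lem:mod}
If a subgroup $A\subset\Mod(\Sigma)$ fixes a puncture and does not contain $\FF$, then $A$ is solvable.
\end{lemma}

\begin{proof}
A finite subgroup of $A$ is realized by conformal automorphisms \cite{Ker}. They fix a puncture, so the subgroup is cyclic. Suppose that $A$ preserves no multicurve. Then $A$ is an extension of a trivial, infinite cyclic or infinite dihedral group by a finite normal subgroup, and so is solvable.

Otherwise we use induction on the number of curves in a pants decomposition. Cut $\Sigma$ along an invariant multicurve into punctured surfaces $\Sigma_1,\ldots,\Sigma_l$. Order them so that $\Sigma_1$ contains the fixed puncture and each later piece is adjacent to an earlier one. Put $A_0=A$, and let $A_i$ be the kernel of $A_{i-1}\to\Mod(\Sigma_i)$. This is well defined: $A_{i-1}$ fixes all punctures of the earlier pieces, so it preserves $\Sigma_i$ and fixes one of its punctures. By induction $A_{i-1}/A_i$ is solvable. The group $A_l$ consists of products of Dehn twists along disjoint curves, so it is abelian.
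\end{proof}

\noindent{\bf Proof of Theorem~\ref{thm:surf}.}
By double transitivity the surface is connected and has no boundary. Choose distinct points $x_0,\ldots,x_5$, and let $G_1$ be the subgroup which fixes $x_0$ and permutes the other five points. It surjects onto the symmetric group $S_5$. If the surface is not orientable, lift $G_1$ to the orientation cover so that it fixes a point over $x_0$. In either case let $G_2\subset G_1$ be the orientation preserving subgroup. Its image in $S_5$ has index at most two, and so is not solvable.

Remove the six points, or all their preimages, and call the result $\Sigma$. The homomorphism $G_2\to S_5$ factors through the image of $G_2$ in $\Mod(\Sigma)$. So this image is not solvable, and it fixes a puncture. By Lemma~\ref{lem:mod} it contains $\FF$. Hence so does $G_2$. \qed

\end{document}
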